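\documentclass[11pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}
\setlist{itemsep=1pt,topsep=3pt}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}[lemma]{Claim}

\newcommand{\tildeO}{\tilde{O}}
\newcommand{\polylog}{\operatorname{polylog}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\RoundRobin}{\textsc{RoundRobin}}
\newcommand{\Share}{\textsc{Share}}
\newcommand{\Sweep}{\textsc{Sweep}}
\newcommand{\Explore}{\textsc{Explore}}
\newcommand{\Contract}{\textsc{Contract}}
\newcommand{\Gather}{\textsc{Gather}}
\newcommand{\LOCAL}{\textsf{LOCAL}}
\newcommand{\myparagraph}[1]{\medskip\noindent\textbf{#1}}
\newcommand{\myitparagraph}[1]{\medskip\noindent\textit{#1}}
\newsavebox{\protbox}
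\newenvironment{protocol}
 {\begin{lrbox}{\protbox}\begin{minipage}{0.93\textwidth}}
 {\end{minipage}\end{lrbox}\begin{center}\fbox{\usebox{\protbox}}\end{center}}

\title{Information Gathering in Ad-Hoc Radio Networks\\ in Near-Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In information gathering (all-to-one communication), the rumors of all vertices of a
radio network must be collected at a target vertex. The network is a directed graph with
$n$ vertices and unknown topology. It need not be strongly connected, so a vertex may never
learn anything about the fate of its transmissions. The best known deterministic protocol,
by Chrobak, Costello and G\k{a}sieniec, takes time $\tildeO(n^{3/2})$, even in acyclic graphs.
We give a deterministic protocol with running time $\tildeO(n)$ for arbitrary directed graphs,
which is optimal up to poly-logarithmic factors. Within this time it delivers each rumor to every
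vertex reachable from its origin, so it also solves gossiping. For labels from a range of
arbitrary size $N$, we show that the complexity of information gathering is $\min\{N,n^2\}$,
up to factors poly-logarithmic in $N$.
\end{abstract}

\section{Introduction}

The three basic communication tasks in a network are broadcasting (one-to-all), gossiping
(all-to-all) and information gathering (all-to-one). In the last two, every vertex starts with
a message of its own, called a \emph{rumor}. Information gathering asks for all rumors to be
delivered to a target vertex, and it assumes only that the target is reachable from all vertices.

We consider deterministic protocols in \emph{ad-hoc radio networks}~\cite{CGGPR02}.
Such a network is a directed graph on $n$ vertices with distinct labels from
$[N]=\{0,1,\dots,N-1\}$, where in the standard setting $N=O(n)$. The vertices do not know the
graph. A transmission goes to all out-neighbors of the sender, but a vertex hears it only if none
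of its other in-neighbors transmits in the same step. A collision cannot be told from silence.
Messages may be arbitrarily long.

All three tasks can be completed in $O(n^2)$ steps by letting the vertices take turns.
For broadcasting, Chrobak, G\k{a}sieniec and Rytter~\cite{CGR02} reduced this to $O(n\log^2 n)$,
and later work~\cite{DeMarco10,CD16} came close to the $\Omega(n\log n)$ lower bound~\cite{CMS03}.
For gossiping, the bound\footnote{The notation $\tildeO(\cdot)$ suppresses factors that are
poly-logarithmic in $N$.} $\tildeO(n^{3/2})$ from~\cite{CGR02} was improved to $\tildeO(n^{4/3})$
by G\k{a}sieniec, Radzik and Xin~\cite{GRX04}. Wu and Chrobak~\cite{WC26} recently obtained
$\tildeO((mn)^{3/5})$ for graphs with $m$ edges, and $\tildeO(\Delta^{1/2}n)$ for $\Delta$-regular graphs.

Information gathering is the most general of these tasks. Gathering followed by one broadcast
solves gossiping, while there is no such reduction in the other direction. The gossiping protocols above use
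strong connectivity to find a vertex holding many rumors, and to announce to the whole network that these
rumors need no further attention. A gathering protocol has no such feedback. The best bound
known is $\tildeO(n^{3/2})$, due to Chrobak, Costello and G\k{a}sieniec~\cite{CCG21}, and
nothing better is known for acyclic graphs. Improving it is one of the open
problems listed in~\cite{WC26}.

\myparagraph{Our contributions.}
We determine the complexity of information gathering up to poly-logarithmic factors.

\begin{theorem}\label{thm:main}
There is a deterministic protocol that, in any ad-hoc radio network with labels from $[N]$, delivers in time
$\tildeO(N)$ the rumor of each vertex $u$ to all vertices reachable from $u$. In particular, if
$N=O(n)$, it completes information gathering in arbitrary directed graphs in time $\tildeO(n)$.
\end{theorem}

Already a star requires $n-1$ steps. Our protocol needs to know only $N$, and it serves all possible
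targets at once. By including its list of in-neighbors in its rumor, each vertex can in fact learn the
entire subgraph from which it is reachable. In a strongly connected graph with $N=O(n)$ the protocol completes gossiping
in time $\tildeO(n)$, improving the bounds in~\cite{GRX04,WC26}. For acyclic graphs
a part of the protocol suffices, and it runs in time $O(N\log^6 N)$.

The proof has two parts. In Section~\ref{sec:acyclic} we treat acyclic graphs. There, a vertex
transmits in time slots assigned to its \emph{ancestors}, so a rumor that has to cross a large part of
the graph has many slots at its disposal. In Section~\ref{sec:general} we reduce the general
case to the acyclic one. We show that every failure of the acyclic protocol is caused by a nearby cycle, and that
$O(\log^2 N)$ rounds of contracting the cycles that the vertices are able to detect eliminate all cycles.

The dependence on $N$ in Theorem~\ref{thm:main} cannot be avoided. Combining that theorem with known bounds for selectors,
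in Section~\ref{sec:labels} we obtain the complexity for every label range.

\begin{theorem}\label{thm:labels}
Let $3\le n\le N$ be known to the vertices. The optimal time of deterministic information gathering in
$n$-vertex networks with labels from $[N]$ is $\Omega(\min\{N,n^2\})$ and $\tildeO(\min\{N,n^2\})$.
\end{theorem}

\myparagraph{Other related work.}
Several ideas that we use come from earlier papers. Scheduling transmissions by the labels of the
data that a vertex holds, and not just by its own label, appears in the \textsc{TripleSel} protocol
of~\cite{WC26}. Selectors that isolate vertices in a prescribed order were introduced in~\cite{GRX04} and
studied in~\cite{KSYC24}. Repeating a recorded sequence of transmissions with new contents is also an idea
from~\cite{GRX04}. Charging the delays along a critical path to the competing vertices, and the division of the
problem into an acyclic and a strongly connected part, follow~\cite{CCG21}, although we
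do not use a gossiping protocol as a subroutine. The averaging argument in Claim~\ref{cla:rank} resembles the
pivot arguments used for parallel reachability~\cite{Fineman18}.

Near-linear time for gathering was previously known in three settings: for trees~\cite{CCGK18}, for acyclic graphs
when senders receive acknowledgements~\cite{CCG21}, and with randomization. (It is observed in~\cite{CCG21} that the randomized gossiping
protocols from~\cite{CGR04,LP02} can be adapted to gathering.) If a message can hold only one rumor, then
$\Omega(n^2)$ steps may be needed even when the graph is known~\cite{GP02}.

\section{Preliminaries}\label{sec:prelim}

\myparagraph{Ad-hoc radio networks.}
The network is a directed graph $G=(V,E)$, and we identify its vertices with their labels, so $V\subseteq[N]$.
We assume that $N\ge2$ and put $L=\lceil\log_2 N\rceil$. The model is as follows.
\begin{itemize}
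\item Initially a vertex knows only its label, its rumor and $N$. All vertices start together, and
time proceeds in synchronous steps.
\item In each step a vertex either transmits or listens. Its choice depends on its label and on the messages it has
received so far.
\item A listening vertex receives a message if and only if exactly one of its in-neighbors transmits.
Otherwise it learns nothing.
\item Message size and local computation are unrestricted.
\end{itemize}
Each of our procedures is padded to a length known in advance, so all vertices start and end it
simultaneously.

\myparagraph{Trails and replays.}
A vertex may discard a message that it receives. If it does not, we say that it \emph{accepts} the message.
The \emph{schedule} $\Sigma$ of an execution records which vertices transmit in each step and which messages are
accepted. Its number of steps is $|\Sigma|$. A \emph{trail} of $\Sigma$ is a walk $v_0,v_1,\dots,v_k$,
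with $k\ge0$, for which there are steps $t_1<\dots<t_k$ such that $v_i$ accepts a message from $v_{i-1}$ in step $t_i$.
Every part of a trail is a trail.

Each message contains the sender's label and all data that the sender has collected in the current execution, so data moves from
$a$ to $b$ exactly when there is a trail from $a$ to $b$. Every vertex remembers its own part of $\Sigma$.
The vertices can therefore \emph{replay} $\Sigma$ at any later time, by transmitting and accepting in the same
steps as before. A replay has the same trails, and it can carry new data.

\myparagraph{Clusters.}
Our protocol maintains a partition of $V$ into \emph{clusters}. Each cluster induces a strongly connected subgraph of $G$,
and this subgraph is known to all its members. The \emph{name} of a cluster is its smallest label. The
\emph{cluster graph} has an edge from a cluster $Y$ to a cluster $Y'\ne Y$ if $G$ has an edge from $Y$ to $Y'$.
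A union of clusters is called \emph{acyclic} if its clusters induce an acyclic subgraph of the cluster graph.

\myparagraph{Basic protocols.}
Protocol $\RoundRobin$ has $N$ steps, and in step $v$ only vertex $v$ transmits. Thus a message crosses every edge. We
run it once at the start, so that all vertices know their in-neighbors.

Protocol $\Share$ exchanges all data within every cluster in $2N$ steps. Let $Y$ be a cluster with name $r$.
List the vertices of $Y$ by decreasing distance to $r$, and then again by increasing distance from $r$,
with distances taken in $G[Y]$. In two executions of $\RoundRobin$ there are $2|Y|$ steps reserved for
the labels in $Y$. In the $i$-th of these steps, the $i$-th vertex on the list transmits instead.
Only messages from the receiver's own cluster are accepted. There are no collisions, so
there is a trail, via $r$, between any two vertices of $Y$.

\myparagraph{The $\LOCAL$ model.}
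In Section~\ref{sec:contract} we simulate algorithms in the $\LOCAL$ model, where in one round each vertex of an undirected graph
exchanges arbitrary messages with all its neighbors. We use two published results. For graphs with at most $N$ vertices and
$O(\log N)$-bit identifiers, the following can be computed deterministically in $\polylog(N)$ rounds:
\begin{itemize}
\item a coloring with $O(\log N)$ colors in which every connected component of every color class has diameter
$O(\log N)$ (Rozho\v{n} and Ghaffari~\cite{RG20});
\item a maximal matching (Ha\'n\'ckowiak, Karo\'nski and Panconesi~\cite{HKP01}).
\end{itemize}

\section{An Auxiliary Selector}\label{sec:selector}

A \emph{request} is a pair $(X,X')$ with $X'\subseteq X\subseteq[N]$, $X\neq\emptyset$ and $|X'|\ge|X|/2$.
Its \emph{size} is $|X|$, and the size of a list of requests is the sum of their sizes.
An \emph{entry} is a pair $(p,Q)$ with $p\in[N]$ and $Q\subseteq[N]$. Given $P\subseteq[N]$, we say that this entry
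\emph{$P$-serves} the request $(X,X')$ if $p\in P$ and $Q\cap X=\{x\}$ for some $x\in X'$.
A sequence of entries $(p_1,Q_1),\dots,(p_\tau,Q_\tau)$ $P$-serves a list of $k$ requests if there are
indices $t_1<\dots<t_k$ such that entry $t_i$ $P$-serves the $i$-th request, for all $i$.

We call the sequence a \emph{token selector} if, for every non-empty $P\subseteq[N]$, it $P$-serves every list of
requests of size at most $16|P|$. Informally, the entries belonging to any set $P$ of labels suffice to resolve
a total contention proportional to $|P|$.

\begin{lemma}\label{lem:selector}
There is a token selector of length $\tau=O(N\log^2N)$.
\end{lemma}

\begin{proof}
Let $\gamma=\lceil160\ln(5N)\rceil$ and $\tau=16\gamma N(L+1)$. Choose the entries independently. For entry $t$,
choose $p_t\in[N]$ and $e_t\in\{1,\dots,L+1\}$ uniformly, and put each label into $Q_t$ independently with probability $2^{-e_t}$.

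Fix a set $P$ with $|P|=s$, and a request $(X,X')$ of size $c$. If $e_t=\lceil\log_2c\rceil+1$, then
$q=2^{-e_t}$ satisfies $1/(4c)<q\le1/(2c)$. In this case $Q_t\cap X$ is a single element of $X'$ with probability
\[
|X'|\,q\,(1-q)^{c-1}\;\ge\;\frac c2\cdot\frac1{4c}\cdot\frac12\;=\;\frac1{16}.
\]
So each entry $P$-serves the request with probability at least $\pi=s/(16N(L+1))$, whatever the request is.

Now fix a list of size at most $16s$, and serve its requests greedily. The list has at most $16s$ requests, so the
probability of failure is at most the probability that a binomial variable with parameters $\tau,\pi$ is less than $16s$.
This variable has mean $\gamma s\ge32s$. By the Chernoff bound, the probability of failure is at most $e^{-\gamma s/8}\le(5N)^{-20s}$.

To encode a list, write down the elements of its sets $X$ in order, each with two bits that say whether it is in $X'$ and whether
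it starts a new request. Hence there are at most $N^s(4N+1)^{16s}\le(5N)^{17s}$ choices of $P$ and the list.
As $\sum_{s\ge1}(5N)^{-3s}<1$, some sequence of entries works for all of them.
\end{proof}

From now on we fix the lexicographically first token selector of this length. All vertices can compute it from $N$.

\section{A Protocol for Acyclic Graphs}\label{sec:acyclic}

\myitparagraph{Overview.}
Suppose for a moment that $G$ is acyclic and that all vertices know their ancestors. For each entry $(p,Q)$,
let the descendants of $p$ that belong to $Q$ transmit. Consider a rumor that has to travel from $u$ to $y$, and let $w$ be the number
of vertices on paths from $u$ to $y$. If $p$ is one of them, then only descendants of $u$ transmit, so all
unrelated vertices are silent. The difficulty is that different labels $p$ produce different sets of competitors, and these
sets can be chosen to defeat each entry separately.

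To get around this, we find (in the analysis only) a set $P$ of more than $w/4$ labels with the following property. Each vertex
between $u$ and $y$ either descends from \emph{all} of $P$, or has a smaller value of a certain rank function.
Vertices of the second kind get the rumor earlier, by induction. Vertices of the first kind face the same competitors for all
$p\in P$, so one pass through the token selector reaches them all. There are only $O(\log^2N)$ ranks.
This is Procedure~$\Sweep$. The ancestors are learned by doubling, in Procedure~$\Explore$.

Section~\ref{sec:general} will need both procedures for graphs that are only locally acyclic, and with clusters in place of vertices,
so we present them in this generality. Both take as an argument a union of clusters $A$. Vertices in $A$ are \emph{active}. The other vertices
neither transmit nor accept messages, also in the calls to $\RoundRobin$ and $\Share$.

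\subsection{Sweeping Procedure}

Every active vertex $z$ is given a set $K(z)\subseteq[N]$ of \emph{tokens}, the same for all members of a cluster.
If $p\in K(z)$, we say that $z$, or its cluster, \emph{holds} $p$.
For a cluster $Y$ and a label $p$, the \emph{gate} $E_p(Y)$ is the set of vertices of $Y$ that have an active in-neighbor
outside $Y$ that holds $p$. For each non-empty set $F\subseteq Y$, fix an \emph{$F$-order} of $Y$: it begins with the vertices of $F$, and
each later vertex has an in-neighbor that comes before it. Such an order exists because $G[Y]$ is strongly connected, and
all members of $Y$ can compute the same one.

\begin{protocol}
\textbf{Procedure} $\Sweep(A,K)$\\
Run $\RoundRobin$ and $\Share$, so that each cluster learns all its gates.\\
\textbf{For} rounds $0,1,\dots,(L+1)(3L+1)-1$: run $\RoundRobin$ and $\Share$, and then process
the entries $t=1,\dots,\tau$ of the token selector as follows.
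\begin{description}[font=\normalfont\itshape]
\item[External steps.] There is one step for each pair $(i,b)\in\{1,\dots,L\}\times\{0,1\}$. In this step $z$ transmits
if $z$ holds $p_t$, $z\in Q_t$, and the $i$-th bit of the name of its cluster is $b$.
\item[Internal step.] In each cluster $Y$ that holds $p_t$ and has $F=E_{p_t}(Y)\neq\emptyset$, one vertex transmits.
It is the next vertex, cyclically, in the $F$-order of $Y$. (The cluster keeps a separate pointer for each set $F$, and advances it after each use.)
\end{description}
\end{protocol}

The running time is $O(L^2\cdot\tau\cdot L)=O(N\log^5N)$.

To state the guarantee, let $I\subseteq A$ be an acyclic union of clusters. For $a,b\in I$, write $a\preceq b$ if $G[I]$ has a path from $a$ to $b$,
and let $I[a,b]=\{z\in I: a\preceq z\preceq b\}$. Note that $a\preceq b\preceq a$ holds exactly when $a$ and $b$ are in the same cluster.
We call the token sets \emph{$m$-accurate for $I$} if the following two conditions hold.
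\begin{enumerate}[label=(A\arabic*)]
\item If an active vertex $x$ holds a token $p\in I$, and $x$ is in $I$ or has an edge into $I$, then $x\in I$ and $p\preceq x$.
\item If $p\preceq x$ and $|I[p,x]|\le m$, then $x$ holds $p$.
\end{enumerate}

\begin{lemma}\label{lem:sweep}
Suppose that the token sets are $m$-accurate for $I$. If $u\preceq y$ and $|I[u,y]|\le m$, then $\Sweep(A,K)$ has a trail from $u$ to $y$.
\end{lemma}

\begin{proof}
Fix $u$, and call a vertex \emph{informed} once a trail from $u$ has reached it. For $z\succeq u$ let
\[
w(z)=|I[u,z]|,\qquad k(z)=\lfloor\log_2w(z)\rfloor,\qquad h(z)=|\{z'\in I[u,z]:k(z')=k(z)\}|,
\]
\[
\rank(z)=(3L+1)\,k(z)+\lceil\log_{4/3}h(z)\rceil .
\]
These functions are constant on clusters, and we apply them to clusters as well. We have $0\le k(z)\le L$ and
$0\le\lceil\log_{4/3}h(z)\rceil\le3L$, so every rank is the number of some round.

\begin{claim}\label{cla:rank}
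For each $y\succeq u$ there is a set $P\subseteq I[u,y]$ with $|P|>w(y)/4$ such that, if $z\in I[u,y]$ and $p\not\preceq z$ for some $p\in P$,
then $\rank(z)<\rank(y)$.
\end{claim}

To prove this, let $w=w(y)$ and $h=h(y)$. Call $z\in I[u,y]$ \emph{heavy} if $k(z)=k(y)$, so that there are $h$ heavy vertices.
Let $P$ consist of those $p\in I[u,y]$ for which $p\preceq z$ holds for at least $h/4$ heavy vertices $z$.
We count the pairs $p\preceq z$ with $p\in I[u,y]$ and $z$ heavy. Each heavy $z$ is in $w(z)\ge2^{k(y)}>w/2$ such pairs, and so
$hw/2<|P|h+wh/4$. This gives $|P|>w/4$.

Now let $z\in I[u,y]$, $p\in P$ and $p\not\preceq z$. If $k(z)<k(y)$ then $\rank(z)<\rank(y)$. Otherwise $k(z)=k(y)$, and $h(z)$ is the number of heavy vertices
in $I[u,z]$. None of the heavy vertices $z'\succeq p$ is among them, so $h(z)\le\frac34h$, and again $\rank(z)<\rank(y)$.
This proves Claim~\ref{cla:rank}.

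\smallskip
We show, by induction on $\rank(y)$, that every $y\succeq u$ with $w(y)\le m$ is informed by the end of round $\rank(y)$.
Fix $y$, consider this round, and take $P$ from Claim~\ref{cla:rank}. Let
\[
U=\{z\in I[u,y]: p\preceq z\text{ for all }p\in P\},\qquad Z=I[u,y]\setminus U .
\]
Both sets are unions of clusters, and $y\in U$. By induction, all of $Z$ is informed before the round starts.
Call a cluster in $U$ \emph{early} if it contains $u$ or has an in-neighbor in $Z$, and \emph{late} otherwise. The early clusters
are informed by the calls to $\RoundRobin$ and $\Share$ that open the round.

For a late cluster $Y$ and $v\in Y$, let $X(v)$ be the set of in-neighbors of $v$ in $U\setminus Y$. Let $E(Y)=\{v\in Y:X(v)\neq\emptyset\}$.
This set is non-empty, since a path from $u$ to $Y$ in $G[I]$ enters $Y$ from a vertex of $I[u,y]$, and this vertex is not in $Z$.

\begin{claim}\label{cla:hop}
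Let $Y$ be a late cluster.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $v\in Y$, $p_t\in P$ and $Q_t\cap X(v)=\{x\}$, then $v$ accepts a message from $x$ during entry $t$.
\item Once $E(Y)$ is informed, all of $Y$ is informed within $2|Y|$ further entries with $p_t\in P$.
\end{enumerate}
\end{claim}

Let $p\in P$. For $x\in U$ we have $p\preceq x$ and $I[p,x]\subseteq I[u,y]$, so by (A2) all vertices of $U$ hold $p$.
Conversely, let $x\notin Y$ be an active in-neighbor of $v\in Y$ that holds $p$. By (A1) we have $x\in I$ and $u\preceq p\preceq x\preceq v\preceq y$.
So $x\in I[u,y]$, and $x\in U$ because $Y$ is late. Therefore the in-neighbors of $v$ outside $Y$ that hold $p$ are exactly those
in $X(v)$. In particular, $E_p(Y)=E(Y)$ for all $p\in P$.

For (i), choose a bit in which the name of the cluster of $x$ differs from the name of $Y$. In one of the two external steps for this bit, $x$ transmits
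and all of $Y$ listens. No other in-neighbor of $v$ transmits in this step.

For (ii), consider the entries $t$ for which $Y$ holds $p_t$ and $E_{p_t}(Y)=E(Y)$. They include all entries with $p_t\in P$.
Any $2|Y|$ consecutive such entries contain a full pass through the $E(Y)$-order, starting from its first vertex.
A vertex in $Y\setminus E(Y)$ has no outside in-neighbor that holds $p_t$, so it suffers no collisions in the internal steps of this pass.
It is thus informed by an earlier vertex before its own turn comes. This proves Claim~\ref{cla:hop}.

\smallskip
It remains to show that the token selector is long enough. Let $w^-(Y)=w(Y)-|Y|$.

\begin{claim}\label{cla:list}
For each cluster $Y\subseteq U$ there is a list of requests $\sigma(Y)$, of size at most $2w^-(Y)+2w(Y)$, such that
if the first $t$ entries $P$-serve $\sigma(Y)$, then $Y$ is informed after entry $t$.
\end{claim}

We use induction along a topological order of the clusters. For an early cluster take the empty list. Let $Y$ be late.
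Let $T(z)$ be the least $t\ge0$ such that $z$ is informed after entry $t$ of this round, or $\infty$ if there is none.
Choose $v\in E(Y)$ with maximum $T(v)$. Order $X=X(v)$ as $x_1,\dots,x_c$ so that $T(x_1)\le\dots\le T(x_c)$, and let
\[
X'=\{x_1,\dots,x_{\lceil c/2\rceil}\},\qquad X''=\{x_{\lceil c/2\rceil},\dots,x_c\}.
\]
Each of these sets has at least $c/2$ elements. Choose $x^*\in X''$ with minimum $w(x^*)$, and let $Y'\subseteq U$ be its cluster. Define $\sigma(Y)$
to be $\sigma(Y')$, followed by $(X,X')$, followed by $2|Y|$ copies of the request $(\{0\},\{0\})$.

Suppose that this list is served. Once $\sigma(Y')$ is served, $x^*$ is informed, and hence so is all of $X'$.
When $(X,X')$ is served, $v$ is informed by Claim~\ref{cla:hop}(i), and hence so is all of $E(Y)$. The remaining requests
guarantee $2|Y|$ further entries with $p_t\in P$, and Claim~\ref{cla:hop}(ii) applies.

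To bound the size, let $B=I[u,v]\setminus Y$ and $B'=I[u,x^*]\setminus Y'$. Then $B'\subseteq B$ and $X''\subseteq B$. Every $z\in B'$ has $w(z)<w(x^*)$, so
$X''$ is disjoint from $B'$. Hence
\[
c\;\le\;2|X''|\;\le\;2(|B|-|B'|)\;=\;2\,(w^-(Y)-w^-(Y')).
\]
Also $|Y|\le w(Y)-w(Y')$. Adding $c+2|Y|$ to the bound for $\sigma(Y')$ gives the bound for $\sigma(Y)$, which proves Claim~\ref{cla:list}.

\smallskip
The list for the cluster of $y$ has size at most $4w(y)<16|P|$, so the token selector $P$-serves it. Thus $y$ is informed in this round,
completing the induction.
\end{proof}

\subsection{Exploring Procedure}

The next procedure computes its own token sets. The vertices flood their labels, and use as tokens all labels received so far.

\begin{protocol}
\textbf{Procedure} $\Explore(A)$\\
Run $\Share$.\\
\textbf{For} $j=0,1,\dots,L-1$:
\begin{itemize}
\item[] Let $K(z)$ be the set of all $p$ from which a trail has reached $z$ since the start of this call.
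\item[] Run, in this order: $\Sweep(A,K)$, $\RoundRobin$, $\Share$, $\RoundRobin$, $\Sweep(A,K)$, $\Share$.
\end{itemize}
\end{protocol}

The running time is $O(N\log^6N)$. Each iteration is preceded by $\Share$, so the token sets are constant on clusters, as required.

For $a,b\in A$, write $a\Rightarrow b$ if the whole execution of $\Explore(A)$ has a trail from $a$ to $b$.
This relation is reflexive and contains all edges of $G[A]$. It depends only on the clusters of $a$ and $b$, because the procedure
begins and ends with $\Share$. A union of clusters $I\subseteq A$ is \emph{sealed} if there is no pair $p\in I$, $x\in A\setminus I$ such that
$p\Rightarrow x$ and $x$ has an edge into $I$. In particular, $A$ itself is sealed.

\begin{lemma}\label{lem:explore}
If $I$ is sealed and acyclic, and $G[I]$ has a path from $a$ to $b$, then $a\Rightarrow b$.
\end{lemma}

\begin{proof}
Since $I$ is sealed, a trail that starts in $I$ and ends in $I$, or at an in-neighbor of $I$, lies entirely in $I$.
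So the token sets satisfy (A1) in every iteration.

We show that after $j$ iterations there is a trail from $a$ to $b$ whenever $a\preceq b$ and $|I[a,b]|\le2^j$. For $j=L$ this
is the lemma, and for $j=0$ it is trivial. Assume it for $j$, and let $m=2^j$. The token sets in the next iteration are then $m$-accurate for $I$.

Let $a\preceq b$ and $m<|I[a,b]|\le2m$, and take a path from $a$ to $b$ in $G[I]$. Let $z$ be its first vertex with $|I[a,z]|>m$,
and let $Y$ be the cluster of $z$. Either $z=a$, or by Lemma~\ref{lem:sweep} the first $\Sweep$ takes the data of $a$ to the predecessor of $z$ on the path.
After $\RoundRobin$ and $\Share$, this data is in all of $Y$. If $b\in Y$, we are done. Otherwise the next $\RoundRobin$ takes it to the vertex $v$
at which the path leaves $Y$. Since $I$ is acyclic, $I[a,z]$ and $I[v,b]$ are disjoint subsets of $I[a,b]$. Hence $|I[v,b]|<m$,
and the second $\Sweep$ takes the data to $b$.
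\end{proof}

If $G$ is acyclic, we can use singleton clusters and $A=I=V$. Lemma~\ref{lem:explore} then proves Theorem~\ref{thm:main} for
acyclic graphs, with running time $O(N\log^6N)$.

In general graphs $\Explore$ may fail, but only if a cycle is nearby. A \emph{backward walk} is an infinite sequence of clusters
$Y_0,Y_1,\dots$ such that the cluster graph has an edge from $Y_{s+1}$ to $Y_s$ for each $s$. For $a\in A$, let $R_i(a)$ be the set of vertices that
can be reached from $a$ in at most $i$ steps of the relation $\Rightarrow$. It is a union of clusters for $i\ge1$.

\begin{lemma}\label{lem:obstruction}
If $b\in R_3(a)\setminus R_1(a)$, then there is a backward walk that starts at the cluster of $b$ and stays in $R_3(a)$.
\end{lemma}

\begin{proof}
Let $S=R_3(a)$, and let $J$ be the set of vertices that have a path to $b$ in $G[S]$. It is a union of clusters. If $J$ is not acyclic, we can walk backward
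from $b$ to a cycle, and then around it forever. So suppose that $J$ is acyclic. We derive a contradiction.

Let $Y$ be the first cluster, in a topological order of $J$, that is not contained in $R_1(a)$. Let $I\subseteq J$ be the set of vertices that have a path to $Y$ in $G[S]$.
Then $I$ is acyclic and $I\setminus Y\subseteq R_1(a)$. There is a walk from $a$ to $Y$ made of at most three trails. It lies in $S$, and therefore in $I$.
It enters $Y$ from $I\setminus Y$, so $Y\subseteq R_2(a)$, and thus $I\subseteq R_2(a)$.

If $p\in I$ and $p\Rightarrow x$, then $x\in S$. If moreover $x$ has an edge into $I$, then $x\in I$ by the definition of $I$. So $I$ is sealed.
Now Lemma~\ref{lem:explore} gives $Y\subseteq R_1(a)$, contrary to the choice of $Y$.
\end{proof}

\section{A Protocol for Arbitrary Graphs}\label{sec:general}

\myitparagraph{Overview.}
We enlarge the clusters until the cluster graph is acyclic, and then call $\Explore(V)$.
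A cycle can be contracted if it consists of a few trails, because its vertices can then communicate in both directions by replays.
Other cycles go undetected. But on such a cycle $\Explore$ fails at least twice, and by Lemma~\ref{lem:obstruction} each failure points to another cycle.
Repeating this argument, we will find $2^j$ distinct clusters near any cycle that survives $j$ rounds of contractions. So no cycle survives $L$ rounds.
Here a cycle survives if none of its clusters is changed. New cycles can pass through the new clusters, so we work in phases,
in each phase doubling the size of the clusters that must be present on every cycle.

\subsection{Contracting Procedure}\label{sec:contract}

The argument of Procedure~$\Contract$ is a schedule $\Sigma$ that has already been executed. The procedure first extends $\Sigma$ by one execution of
$\Share$ in all clusters. A \emph{loop} is a closed walk in $G$ that is a concatenation of at most $10L$ trails of the extended schedule.
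Let $\Gamma$ be the undirected graph on $V$ in which two vertices are adjacent if they lie on a common loop.

Every cluster is a clique of $\Gamma$. Every connected component of $\Gamma$ is a union of loops linked by common vertices,
so it induces a strongly connected subgraph of $G$. The task of $\Contract(\Sigma)$ is to make these components the new clusters.

\begin{lemma}\label{lem:contract}
Procedure $\Contract(\Sigma)$ can be implemented in time $\tildeO(|\Sigma|+N)$.
\end{lemma}

\begin{proof}
The components can have large diameter. So we first cover them by strongly connected sets with small overlap, and then merge these sets in the manner of~\cite{GHS83}.

\myitparagraph{Step 1: simulating $\Gamma$.}
If $x$ and $v$ lie on a loop, then the part of the loop from $x$ to $v$ consists of at most $10L+1$ trails. So $10L+1$ replays take the data of
every vertex to all its neighbors in $\Gamma$. We first use this to send each vertex's record of accepted messages, with their steps and senders.
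From these records each vertex can find all loops through itself, and so it knows its neighbors in $\Gamma$.
From now on we can simulate a $\LOCAL$ round in $\Gamma$ in time $O(L(|\Sigma|+N))$.

\myitparagraph{Step 2: covering by pieces.}
Let $\Gamma^2$ be the graph that joins vertices at distance at most $2$ in $\Gamma$. Compute the coloring from~\cite{RG20} for $\Gamma^2$, with $\chi=O(\log N)$ colors.
For each connected component $C$ of a color class in $\Gamma^2$, define a \emph{piece} of this color as the union of all loops that meet $C$.
Equivalently, the piece consists of $C$ and its neighbors in $\Gamma$.

Two vertices adjacent in $\Gamma^2$ lie on intersecting loops. It follows that each piece induces a strongly connected subgraph of $G$, and that it is connected in $\Gamma$.
Pieces of the same color are disjoint, and every vertex and edge of $\Gamma$ is contained in some piece.
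A piece has diameter $O(\log N)$ in $\Gamma$. So after $O(\log N)$ more $\LOCAL$ rounds, every vertex knows each piece that contains it, together with
the in-neighbor lists of all its members.

\myitparagraph{Step 3: merging pieces.}
We maintain a partition of the pieces into \emph{teams}, starting with one piece in each team. The pieces of a team are linked by common vertices, so
the vertices of a team induce a strongly connected subgraph. Each vertex of a team knows the team's pieces and the in-neighbor lists of its members.

Divide time into periods of $\chi N$ steps, indexed by pairs $(c,v)$ of a color and a label. Step $(c,v)$ belongs to the team whose piece of color $c$ contains $v$, if there is one.
No step belongs to two teams, and a team has at least as many steps per period as it has vertices. So, exactly as in $\Share$, two periods
suffice for all teams to exchange data internally, with no collisions. The identifier of a team is the first pair $(c,v)$ that belongs to it.

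Call two teams adjacent if they have a common vertex. A common vertex knows the states of both teams, and it can pass each of them to the other team.
Thus one internal exchange simulates a $\LOCAL$ round in the graph of teams. Compute a maximal matching in this graph~\cite{HKP01}.
Let each unmatched team that is not isolated join one of its neighbors, which is necessarily matched. Each matched pair, together with the teams that joined it,
becomes a new team. These groups have diameter at most $3$, so their members can learn them in $O(1)$ more rounds.

In each component of $\Gamma$ that has more than one team, no team is isolated, so the number of teams at least halves.
There are at most $n$ pieces, so after $L$ iterations each component is a single team, and its members know the subgraph that it induces.

\smallskip
In total we use $\polylog(N)$ replays and $\polylog(N)$ periods, which gives the stated time.
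\end{proof}

\subsection{Main Protocol}

In Phase~$i$, a cluster is called \emph{small} if it has fewer than $2^i$ vertices, \emph{large} if it has at least $2^{i+1}$ vertices,
and \emph{medium} otherwise.

\begin{protocol}
\textbf{Protocol} $\Gather$\\
Run $\RoundRobin$, and let each vertex be a cluster.\\
\emph{Phase $i=0,1,\dots,L$:}
\begin{enumerate}[label=(\alph*)]
\item Let $A$ be the union of the small clusters. Run $\Share$, $\RoundRobin$, $\Explore(A)$, $\RoundRobin$, with all vertices taking part in the calls other than $\Explore$.
Apply $\Contract$ to the schedule of these four calls.
\item \textbf{For} rounds $j=1,\dots,L$: let $A$ be the union of the small and medium clusters. Run $\Explore(A)$, and let $\Sigma_j$ be its schedule.
Apply $\Contract$ to the concatenation $\Sigma_1\Sigma_2\cdots\Sigma_j$.
\end{enumerate}
Run $\Explore(V)$, with the rumors included in the messages.
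\end{protocol}

\myparagraph{Running time.}
There are $O(L^2)$ calls to $\Explore$ and $\Contract$, and each schedule passed to $\Contract$ has length $O(N\log^7N)$.
By Lemma~\ref{lem:contract}, the running time is $\tildeO(N)$.

\myparagraph{Correctness.}
The following lemma gives the invariant.

\begin{lemma}\label{lem:phase}
Suppose that, when Phase~$i$ starts, the union of the small clusters is acyclic. Then, when this phase ends, the union of the small and medium clusters is acyclic.
\end{lemma}

\begin{proof}
We will use the fact that a cluster changed by $\Contract$ is a strongly connected union of at least two old clusters, so it contains a cycle of the old cluster graph.

\begin{claim}\label{cla:two}
After part~(a), every cycle of the cluster graph contains a large cluster or two medium clusters.
\end{claim}

Every changed cluster contains a cycle of old clusters, and hence an old cluster that is not small. So all small clusters are old, and they form no cycle.
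Suppose that some cycle consists of one medium cluster $D$ and some small clusters, and let $Y$ be one of the latter.
As $D$ is not large, exactly one of the old clusters in $D$ is not small. Call it $D_0$.
In the old cluster graph there are paths from $D_0$ to $Y$ and from $Y$ to $D_0$ on which all clusters other than $D_0$ are small.

Take $d\in D_0$ and $y\in Y$. By Lemma~\ref{lem:explore} with $I=A$, the calls $\Share$, $\RoundRobin$, $\Explore(A)$ contain a trail from $d$ to $y$.
Similarly, $\Explore(A)$, $\RoundRobin$, and the $\Share$ appended by $\Contract$ contain a trail from $y$ to $d$. So $d$ and $y$ lie on a loop, and
$Y$ is merged with $D_0$. This contradiction proves Claim~\ref{cla:two}.

\smallskip
Let $\calA_j$ be the set of small and medium clusters at the start of round $j$ of part~(b), and let $\calA_{L+1}$ be this set at the end of the phase.
By Claim~\ref{cla:two}, every cluster changed in round~$1$ is large. So the property in that claim is preserved, and the same holds in all later rounds.
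Therefore $\calA_{j+1}$ consists of the clusters of $\calA_j$ that are not changed in round $j$.

Let $H_j$ be the directed graph on $\calA_j$ formed by the relation $\Rightarrow$ of round $j$. It contains all edges of the cluster graph within $\calA_j$.
Let $\delta_j$ be the distance in $H_1\cup\dots\cup H_j$, and put $\delta_0=\delta_1$. An edge of $H_k$ is realized by a trail of $\Sigma_k$ from any vertex
of its tail to any vertex of its head. So a closed walk of length at most $10L$ in $H_1\cup\dots\cup H_j$ gives a loop in round $j$, and
all its clusters end up merged. Hence, for $j\ge1$,
\begin{equation}\label{eq:girth}
\text{if } Y\in\calA_{j+1},\ D\in\calA_1 \text{ and } \delta_j(Y,D)+\delta_j(D,Y)\le10L, \text{ then } D=Y .
\end{equation}

\begin{claim}\label{cla:growth}
Let $0\le j\le L$, and let $Y_0,Y_1,\dots$ be a backward walk in $\calA_{j+1}$. Then there are an index $s\ge1$ and a set $\calD\subseteq\calA_1$ with $|\calD|>2^j$ such that
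\[
\delta_j(Y_s,D)\le5j+1\quad\text{and}\quad\delta_j(D,Y_0)\le5j+1\qquad\text{for all }D\in\calD .
\]
\end{claim}

We use induction on $j$. For $j=0$, take $s=1$ and $\calD=\{Y_0,Y_1\}$. Let $j\ge1$, and let $\Rightarrow$ refer to round $j$.

There are indices $r<s$ with $Y_s\not\Rightarrow Y_r$. Indeed, the walk repeats a cluster, say $Y_a=Y_b$ with $a<b$, and then $a+1<b$.
If there were no such indices, we would have $Y_a=Y_b\Rightarrow Y_{a+1}\Rightarrow Y_a$, contradicting~\eqref{eq:girth}.
Choose such $r,s$ with $s$ as small as possible. Then $Y_{s-1}\Rightarrow Y_r$, $Y_{s-1}\Rightarrow Y_0$ and $Y_r\Rightarrow Y_0$. Also $Y_s\Rightarrow Y_{s-1}$, as this is an edge of the cluster graph.

So in $H_j$ the distance from $Y_s$ to $Y_r$ is exactly $2$. By Lemma~\ref{lem:obstruction}, there is a backward walk in $\calA_j$ that starts at $Y_r$ and whose
clusters are all within distance $3$ from $Y_s$ in $H_j$. Apply the inductive hypothesis to this walk. Since $\delta_j\le\delta_{j-1}$, we get a set $\calD_1$ with $|\calD_1|>2^{j-1}$ such that
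\begin{equation}\label{eq:first}
\delta_j(Y_s,Y_0)\le2,\qquad \delta_j(Y_s,D)\le5j-1,\qquad\delta_j(D,Y_0)\le5j-1\qquad(D\in\calD_1).
\end{equation}
Now repeat this argument for the backward walk $Y_s,Y_{s+1},\dots$. It gives an index $s'>s$ and a set $\calD_2$ with $|\calD_2|>2^{j-1}$ such that
\begin{equation}\label{eq:second}
\delta_j(Y_{s'},Y_s)\le2,\qquad \delta_j(Y_{s'},D)\le5j-1,\qquad\delta_j(D,Y_s)\le5j-1\qquad(D\in\calD_2).
\end{equation}
If $D\in\calD_1\cap\calD_2$, then $\delta_j(Y_s,D)+\delta_j(D,Y_s)\le10L$, so $D=Y_s$ by~\eqref{eq:girth}. Hence
\[
|\calD_1\cup\calD_2|\;\ge\;2(2^{j-1}+1)-1\;>\;2^j .
\]
By \eqref{eq:first}, \eqref{eq:second} and the triangle inequality, the index $s'$ and the set $\calD_1\cup\calD_2$ satisfy Claim~\ref{cla:growth}.

\smallskip
There are at most $n\le2^L$ clusters in $\calA_1$. So, by Claim~\ref{cla:growth} with $j=L$, there is no backward walk in $\calA_{L+1}$.
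In other words, these clusters form no cycle.
\end{proof}

We can now finish the proof of Theorem~\ref{thm:main}. In Phase~$0$ there are no small clusters. The small and medium clusters at the end of Phase~$i$
are the small clusters of Phase~$i+1$, so Lemma~\ref{lem:phase} applies to all phases. In Phase~$L$ no cluster is large, so after this phase $V$ is acyclic.
By Lemma~\ref{lem:explore} with $I=A=V$, the final call to $\Explore$ delivers the rumor of each vertex to all vertices reachable from it.

\section{Gathering with Large Labels}\label{sec:labels}

In this section we prove Theorem~\ref{thm:labels}.

\myparagraph{Upper bound.}
Theorem~\ref{thm:main} gives time $\tildeO(N)$. For the other bound we use a permutation selector~\cite{KSYC24}. It is a sequence
$S_1,S_2,\dots$ of $O(n^2\log N)$ subsets of $[N]$ such that, for every $n$-element set $V\subseteq[N]$ and every ordering $v_1,\dots,v_n$ of $V$,
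there are $t_1<\dots<t_n$ with $S_{t_i}\cap V=\{v_i\}$ for all $i$. Let the vertices in $S_t$ transmit in step $t$. Any simple path in $G$ is a prefix of some
ordering of $V$, so it is a trail. All rumors thus reach the target in time $O(n^2\log N)$.

\myparagraph{Lower bound.}
Consider stars in which $n-1$ leaves with labels from $[N-1]$ have edges to a target with label $N-1$, and suppose that a protocol completes gathering on all of them in $T$ steps.
A leaf never receives a message, so a leaf with label $v$ transmits in a set of steps $F_v$ that depends only on $v$. Each leaf must be heard by the target.
Hence none of the $N-1$ sets $F_v$ is covered by the union of $n-2$ others. Bassalygo's bound (see~\cite{DR82}) says that if none of $M$ subsets of
a $T$-element set is covered by $d$ others, where $1\le d<M$, then $T\ge\min\{M,\binom{d+2}2\}$. So $T\ge\min\{N-1,\binom n2\}$, which completes the proof.

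\section{Final Comments}

We made no attempt to optimize the poly-logarithmic factor in Theorem~\ref{thm:main}. Most of it comes from simulating $\LOCAL$ algorithms in $\Contract$.
Finding the true exponent of the logarithm remains open, even for acyclic graphs.

Like the selectors used in the fastest broadcasting protocols, our token selector is obtained by a probabilistic argument, and computing it by exhaustive search takes exponential time.
An explicit token selector of length $\tildeO(N)$ would be of interest.

For $N\ge n^2$, Theorem~\ref{thm:labels} shows that gathering takes quadratic time, whereas gossiping takes time $\tildeO(n^{4/3})$ for any polynomial label range~\cite{GRX04}.
Our method relies on $\RoundRobin$, and it does not give near-linear time for gossiping with such labels. Can strong connectivity be used to rename the vertices in time $\tildeO(n)$?

\end{document}
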